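\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\cA{\mathcal{A}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\vf{\varphi}
\def\ve{\varepsilon}
\def\fh{\mathfrak{h}}
\def\bn{\mathbf{n}}
\def\bu{\mathbf{u}}
\def\bv{\mathbf{v}}
\def\sn{\mathsf{n}}

\begin{document}

\title[Absence of phase transitions for the Lorentz gas]
{The geometric pressure of the Lorentz gas: absence of phase transitions for almost every table}
\author{Claude}
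\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the pressure $P(t)$ of the geometric potentials $-t\log J^uT$ for the planar periodic Lorentz gas with finite horizon. Baladi and Demers proved analyticity of $P$ and uniqueness of equilibrium states for $t$ below a finite threshold $t_*$. We show that no table has a phase transition at $t_*$, and that the only transition which could occur at positive $t$ is a single freezing transition. Our main result is that for almost every table, and for every table whose scatterers are congruent disks, there is none: $P$ is analytic on $(0,\infty)$ and each equilibrium state is unique and exponentially mixing. For almost every table this remains true after adding an arbitrary H\"older potential, so that logarithmic moment generating functions are analytic on the whole real line. The proof combines a sharp criterion for a weighted transfer operator to have a spectral gap with a transversality argument which keeps measures of zero entropy away from grazing collisions.
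\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A Sinai billiard, or periodic Lorentz gas, describes a point particle which moves freely on the 2-torus and bounces elastically off a finite number of strictly convex scatterers. Its collision map $T$ preserves a smooth measure $\mu_0$ whose statistical properties are well understood. We mention the work of Sinai \cite{Si} on ergodicity and mixing, of Young \cite{Y} on exponential decay of correlations, of Rey-Bellet and Young \cite{RY} on large deviations near the mean, and of Demers and Zhang \cite{DZ} on the spectrum of the transfer operator.

The measure $\mu_0$ is the member $t=1$ of the family of equilibrium states for the geometric potentials $-t\log J^uT$. For a transitive Anosov diffeomorphism the pressure $P(t)$ of this family is analytic. For billiards the potential is unbounded, there is no finite Markov partition, and phase transitions become a real possibility. Chen, Wang and Zhang \cite{CWZ} treated $t$ close to $1$. Baladi and Demers \cite{BD2} proved analyticity of the pressure, and uniqueness and exponential mixing of equilibrium states, for $0<t<t_*$, where $t_*>1$ is a finite number determined by the table. What happens at and beyond $t_*$ has remained open, and $(0,t_*)$ is still the range reported in the surveys \cite{De,DL}. At the other end, $P(t)$ can be infinite for $t<0$ \cite{CDLZ}. The measure of maximal entropy, $t=0$, is studied in \cite{BD1,DK,CD}, and Carrand \cite{Ca} has treated bounded potentials under additional hypotheses.

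In this paper we address the whole range $t>0$. For every table, we extend the results of \cite{BD2} up to a threshold $t_c>t_*$ beyond which $P$ is linear. We then prove that $t_c=\infty$ for almost every table, for a residual set of tables, and for all tables formed by congruent disks, such as the classical triangular Lorentz gas. For almost every table, a H\"older potential of any size may be added.

A related approach appears in the work of Demers, Rey-Bellet and Zhang \cite{DRZ} on the fluctuations of entropy production. They identify a moment generating function with the leading eigenvalue of a weighted transfer operator, and they keep this eigenvalue isolated over a prescribed range of parameters by comparing an upper bound, given by the largest weight of an orbit, with a lower bound on the spectral radius. In their setting the comparison succeeds because the external forces are small, so the weight is nearly constant. Our criterion is a sharp comparison of a similar kind, and we verify it with no smallness assumption. Since our weights are large and singular, we let the operators act on an induced system instead of an anisotropic space.

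Several ideas are borrowed. Conditions comparing the pressure with the largest weight go back to Hofbauer and Keller \cite{HK}, and $t_*$ is defined by a condition of this kind. Our induced systems are Young towers \cite{Y} over symbolic versions of Pesin blocks, in the spirit of \cite{Cl,BCS}. Proposition~\ref{prop:ifs} adapts an argument from one-dimensional dynamics due to Inoquio-Renteria and Rivera-Letelier \cite{IR} and to Li and Rivera-Letelier \cite{LR}. Lemma~\ref{lem:triple} is a dimension count of the type used by Petkov and Stoyanov \cite{PS}.

The paper is arranged as follows. Section~\ref{sec:informal} explains the mechanism informally, and Section~\ref{sec:results} contains the model and the results. Section~\ref{sec:frame} lists the geometric properties we use, which are verified in Appendix~\ref{app}. The induced transfer operators are defined in Section~\ref{sec:induce}, and their spectral gap is exploited in Section~\ref{sec:gap}. The remaining theorems are proved in Sections~\ref{sec:geo}--\ref{sec:moment}.

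\subsection{Pressure gaps and freezing}\label{sec:informal}

Two growth rates are attached to a potential $\psi$. The pressure $P(\psi)$ is the growth rate of the total weight of all orbits, while the maximal average $\beta(\psi)\le P(\psi)$ is that of the heaviest single orbit. When they are equal, a measure of zero entropy is an equilibrium state and the system is said to be frozen.

Suppose that $P(\psi)>\beta(\psi)$. Among orbits with a given past, those which pass very close to a tangency stay together for a long time, unless they pay for a nearly grazing collision. During this time their weight grows at rate $\beta(\psi)$ only. Close approaches to the singularities are therefore exponentially rare, and a spectral gap results.

To rule out freezing one must show that a measure $\nu$ of zero entropy is never an equilibrium state. If its orbits approach the singularities slowly, they can be modified at bounded cost, which creates entropy. The danger is that they thread narrow gaps between scatterers at every scale. However, the orbits of all measures of zero entropy are eventually described by one list of $e^{\ve n}$ words of length $n$. A given word produces an exponentially close approach only for an exponentially small set of tables, so the Borel--Cantelli lemma disposes of all these measures at once.

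\section{Description of Model and Main Results}\label{sec:results}

\subsection{Assumptions}\label{sec:model}

A table consists of closed convex sets $\Gamma_1,\dots,\Gamma_d\subset\R^2$ and their translates by $\Z^2$, all of which are called scatterers. We assume the following.

\smallskip\noindent
\textbf{(A1)} (\textbf{Dispersing scatterers}) \emph{The scatterers are pairwise disjoint, and their boundaries are $C^3$ with curvature $\cK\ge\cK_{\min}>0$.}

\smallskip\noindent
\textbf{(A2)} (\textbf{Finite horizon}) \emph{Every line meets the interior of a scatterer.}

\smallskip
Let $\tau_{\min}$ be the least distance between two scatterers, and put $\Lambda=1+2\cK_{\min}\tau_{\min}$. The collision map $T$ acts on the space $M$, with the usual coordinates $(r,\vf)$, and preserves $d\mu_0=c\cos\vf\,dr\,d\vf$. We write $\cS_0=\{\cos\vf=0\}$ and $\cS=\cS_0\cup T^{-1}\cS_0$. Let $M'$ be the set of points whose orbit avoids $\cS_0$.

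It is convenient to compactify $M'$. A \emph{trajectory} is a bi-infinite polygonal line which avoids the interiors of the scatterers, and obeys the law of reflection at its vertices $q_k$, $k\in\Z$. Consecutive vertices lie on the boundaries of distinct scatterers. A point of tangency may or may not be declared a vertex. Trajectories modulo $\Z^2$ form a compact space $\Omega\supset M'$. The shift on $\Omega$ is a homeomorphism extending $T|_{M'}$, and we denote it by $T$ as well. Let $X$ be the closure of $M'$ in $\Omega$. For $x\in\Omega$ we write $x_k=(r_k,\vf_k)\in M$ for the $k$th collision, $\cK_k$ for the curvature there, and $\tau_k$ for the length of the flight $[q_k,q_{k+1}]$. Note that
\begin{equation}\label{eq:nofix}
q_{k+1}-q_k\notin\Z^2,
\end{equation}
since otherwise translates of this flight would form a line violating \textbf{(A2)}.

Let $a_k$ be the pair of scatterers, modulo $\Z^2$, joined by the $k$th flight. Ignoring all other scatterers, the points of one scatterer from which a second one is visible form a proper closed arc. Thus $q_k$ lies in the intersection of two arcs determined by $a_{k-1}$ and $a_k$, and this intersection has at most two components. The $k$th \emph{letter} of $x$ consists of $a_{k-1}$, $a_k$ and the component containing $q_k$. Letters range over a finite set $\cA$ and depend continuously on $x$. We write $x\sim_Iy$ if $x$ and $y$ have the same letters at all times in $I$.

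\subsection{Potentials and pressure}

A function $g:\Omega\to\R$ is \emph{admissible} if there are $C>0$ and $\rho<1$ such that $|g(x)-g(y)|\le C\rho^n$ whenever $x\sim_{[-n,n]}y$. By \textbf{(H1)} below, H\"older functions on $M$ are admissible, as are the flight time and the displacement $q_1-q_0$. By a \emph{potential} we mean a function
\begin{equation}\label{eq:pot}
\psi=t\log\cos\vf_0+g,\qquad t>0,\quad g\text{ admissible}.
\end{equation}

The expansion of an unstable wave front over one flight is \cite[Chapters 3 and 4]{CM}
\begin{equation}\label{eq:J}
J=1+\tau_0\Big(B_0+\frac{2\cK_0}{\cos\vf_0}\Big),\qquad\text{where}\quad
\frac1{B_{k+1}}=\tau_k+\frac{\cos\vf_k}{2\cK_k+B_k\cos\vf_k}.
\end{equation}
The recursion contracts $[0,1/\tau_{\min}]$ uniformly, so $B_0$ is admissible and $-t\log J$ is a potential. The function $J$ is the unstable Jacobian in the metric $\cos\vf\,|dr|$, and $\log J$ has the same integral as $\log J^uT$ for every invariant measure on $M'$.

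For a potential $\psi$ we set
\[
P(\psi)=\sup_\nu\Big\{h_\nu(T)+\int\psi\,d\nu\Big\},\qquad \beta(\psi)=\sup_\nu\int\psi\,d\nu,
\]
where $\nu$ ranges over the invariant probability measures on $X$. Both numbers are finite, because $\psi$ is bounded above and $\mu_0$-integrable. A measure attaining $P(\psi)$ is an \emph{equilibrium state}. We say that $\psi$ has a \emph{pressure gap} if $P(\psi)>\beta(\psi)$. Finally, we write $P(t)=P(-t\log J)$ and $\chi_{\min}=-\beta(-\log J)$.

\subsection{Statement of Results}

Our first two theorems hold for every table.

\begin{theorem}[Pressure gap criterion]\label{thm:gap}
Let $\psi$ be a potential with a pressure gap.
\begin{enumerate}
\item There is a unique equilibrium state $\mu_\psi$. It is carried by $M'$, has positive entropy, charges all nonempty open subsets of $M$, and satisfies $\int|\log d(x,\cS)|\,d\mu_\psi<\infty$.
\item Admissible observables have exponential decay of correlations and satisfy the central limit theorem with respect to $\mu_\psi$.
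\item For admissible $f_1,\dots,f_k$, the function $(s,a)\mapsto P(\psi+s\log\cos\vf_0+\sum_ia_if_i)$ is real analytic near the origin of $\R^{1+k}$.
\end{enumerate}
Conversely, a potential without a pressure gap has an equilibrium state of zero entropy.
\end{theorem}

In \cite{BD2} the pressure is defined using only measures on $M'$. By item (1), the two definitions agree whenever there is a pressure gap. The threshold $t_*$ of \cite{BD2} is the supremum of those $t$ for which their pressure exceeds $-t\log\Lambda$.

\begin{theorem}[Geometric potentials]\label{thm:geo}
There is $t_c\in(t_*,\infty]$ with the following properties.
\begin{enumerate}
\item For $0<t<t_c$ the potential $-t\log J$ has a pressure gap. In particular, $P$ is analytic on $(0,t_c)$.
\item For $t\ge t_c$ we have $P(t)=-t\chi_{\min}$.
\item If $\chi_{\min}$ is attained by a periodic orbit without tangencies, then $t_c=\infty$. This is the case whenever the scatterers are congruent disks.
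\end{enumerate}
\end{theorem}

To say what we mean by almost every table, we describe each $\Gamma_i$ by its support function. A table is then a function $\fh\in C^3(\Sigma)$, where $\Sigma$ is a disjoint union of $d$ circles. The tables satisfying \textbf{(A1)} and \textbf{(A2)} form an open set $\cQ$. Let $e_1,e_2,\dots$ enumerate the real trigonometric monomials on the circles of $\Sigma$, and let $V_K$ be the span of $e_1,\dots,e_K$.

\begin{defn}
A Borel subset of $C^3(\Sigma)$ is $K$-null if it meets every translate of $V_K$ in a set of Lebesgue measure zero. A set is negligible if it is covered by countably many sets, each of which is $K$-null for some $K$.
\end{defn}

Negligible sets are shy in the sense of \cite{HSY}. More concretely, let $\xi_j$ be independent random variables with densities, such that $\sum\xi_je_j$ converges in $C^3$ almost surely. By Fubini's theorem, for every $\fh$ the function $\fh+\sum\xi_je_j$ almost surely avoids a given negligible set. In particular the complement of a negligible set is dense, and the notion is also meaningful for $C^\infty$ or analytic tables. The next theorem is our main result.

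\begin{theorem}[Absence of phase transitions]\label{thm:typical}
There is a negligible set $\cN$ such that, for every table in $\cQ\setminus\cN$, every potential has a pressure gap. For these tables the conclusions of Theorem~\ref{thm:gap} hold for $-t\log J+g$, for all $t>0$ and all admissible $g$, and $P(t)$ is analytic on $(0,\infty)$. Moreover, $t_c=\infty$ on a residual subset of $\cQ$.
\end{theorem}

As a consequence, fluctuations of ergodic sums $S_nf=\sum_{j=0}^{n-1}f\circ T^j$ exhibit no phase transition either, however far from the mean.

\begin{theorem}[Logarithmic moment generating function]\label{thm:moment}
Consider a table in $\cQ\setminus\cN$, a potential $\psi$, and $f=(f_1,\dots,f_k)$ with admissible components. For all $a\in\R^k$,
\[
e(a):=\lim_{n\to\infty}\frac1n\log\mu_\psi\big(e^{a\cdot S_nf}\big)=P(\psi+a\cdot f)-P(\psi),
\]
and $e$ is real analytic on $\R^k$. This applies in particular to $\mu_0=\mu_{-\log J}$.
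\end{theorem}

\begin{remark}
We do not decide whether $t_c$ can be finite for an exceptional table. By Theorem~\ref{thm:geo}, such a table would have exactly one phase transition in $(0,\infty)$.
\end{remark}

\section{Abstract Framework}\label{sec:frame}

In this section we isolate the properties of the billiard needed for Theorem~\ref{thm:gap}. The letters $C$ and $c$ denote positive constants whose values may change from line to line. We fix $\theta=\Lambda^{-1/8}$.

For $x\in\Omega$, let $D(x)$ be the distance from the flight $[q_0,q_1]$ to the union of the scatterers other than the two which it joins. The \emph{clearance} of $x$ is
\[
\delta(x)=\min\{\cos\vf_0,\ \cos\vf_1,\ D(x)\}.
\]
Thus $x\in M'$ if and only if $\delta(T^kx)>0$ for all $k$. In Appendix~\ref{app} we show that
\begin{equation}\label{eq:dist}
c\,\delta(x)^2\le d(x_0,\cS)\le C\delta(x),
\end{equation}
and that every table has the following five properties.

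\medskip\noindent
\textbf{(H1) Contraction.} If $x\sim_{[-n,n]}y$, then $d(x_0,y_0)+|\delta(x)-\delta(y)|\le C\theta^{4n}$. In particular, the letters identify $\Omega$ and $X$ with subshifts of $\cA^\Z$.

\medskip\noindent
\textbf{(H2) Transversality to the singularities.} Fix the letters on $[-n,0]$, and let $\eta>0$. The points $x_0$ for which $x$ has these letters and $\delta(x)\le\eta$ are covered by at most $C$ sets of diameter at most $C(\eta+\theta^{4n})$.

\medskip\noindent
\textbf{(H3) Separation requires grazing.} Suppose that $\gamma=\cos\vf_1(x)\cos\vf_1(y)$ is positive and $d(x_0,y_0)\le c\gamma^2$. Then $a_0(x)=a_0(y)$ and $d(x_1,y_1)\le C\gamma^{-1}d(x_0,y_0)$.

\medskip\noindent
\textbf{(H4) Splicing.} There is $m_0$ such that the following holds for $m\ge m_0$. If $x\sim_{[-m,m]}y$, and $\delta(T^kx),\delta(T^ky)\ge\theta^{m+|k|}$ for all $k\in\Z$, then there is $z\in M'$ with $z\sim_{(-\infty,m]}x$ and $z\sim_{[-m,\infty)}y$. We call $z$ the splice of $x$ and $y$.

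\medskip\noindent
\textbf{(H5) Connecting orbits.} If $x,y\in M'$ are periodic, then for every sufficiently large $n$ there is $z\in M'$ with $z\sim_{(-\infty,0]}x$ and $T^nz\sim_{[0,\infty)}y$.

\section{Definition of the Induced Transfer Operators}\label{sec:induce}

Throughout this section $\psi$ is an arbitrary potential, and $P=P(\psi)$, $\beta=\beta(\psi)$.

\subsection{Partition functions}

For $E\subset X$, define
\[
Z_n(\psi,E)=\sum_{w\in\cA^n}\ \sup\big\{e^{S_n\psi(x)}: x\in E\text{ has the letters $w$ on }[0,n)\big\},
\]
with $\sup\emptyset=0$. We omit $\psi$ when it is understood, and $E$ when $E=X$.

\begin{lemma}\label{lem:vp}
We have $P=\lim\frac1n\log Z_n$ and $\beta=\lim\frac1n\max_XS_n\psi$. The function $\nu\mapsto h_\nu+\int\psi\,d\nu$ is upper semicontinuous, and both $P$ and $\beta$ are attained by ergodic measures. If $\mu$ is an ergodic equilibrium state and $\mu(E_n)\to1$, then $\frac1n\log Z_n(E_n)\to P$.
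\end{lemma}

\begin{proof}
The limits exist by subadditivity, and they dominate $P$ and $\beta$ by Jensen's inequality and by invariance. Entropy is upper semicontinuous on a subshift, and $\psi$ is the decreasing limit of the continuous functions $\psi_j=\max\{\psi,-j\}$. This gives the semicontinuity. By the classical variational principle there are measures $\nu_j$ with $h_{\nu_j}+\int\psi_j\,d\nu_j\ge\lim\frac1n\log Z_n$. A limit point of $(\nu_j)$ satisfies this inequality for every $\psi_i$, hence for $\psi$. The argument for $\beta$ is the same, and one then passes to ergodic components. The last statement follows from the Shannon--McMillan--Breiman and ergodic theorems.
\end{proof}

\subsection{Bases and loops}

Let $\ell(x)$ be the least integer $\ell\ge0$ such that $\delta(y)\ge\theta^\ell$ for all $y\in\Omega$ with $y\sim_{[-\ell,\ell]}x$. We put $\ell(x)=\infty$ if there is none, and write $\ell_k(x)=\ell(T^kx)$. By minimality and \textbf{(H1)},
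\begin{equation}\label{eq:ell}
\theta^{\ell(x)}\le\delta(x)\le C\theta^{\ell(x)}.
\end{equation}
The advantage of $\ell$ over $\delta$ is that it is given by a stopping rule:
\begin{equation}\label{eq:stop}
y\sim_{[-\ell(x),\ell(x)]}x\quad\Longrightarrow\quad\ell(y)=\ell(x).
\end{equation}
For $m\ge m_0$, define compact subsets of $M'$ by
\[
R_m=\{x:\ell_k(x)\le m+|k|\text{ for all }k\in\Z\},\qquad R_m(x)=\{y\in R_m: y\sim_{[-m,m]}x\}.
\]
A set $R=R_m(x)$ is called a \emph{base}. If $y\in R$ first returns to $R$ at time $n\ge1$, its word on $[-m,n+m]$ is called a \emph{loop} $w$, of length $\sn(w)=n$. Let $\cW$ be the set of loops. Since its ends are prescribed, a loop is determined by its letters on $[0,n)$.

\begin{lemma}\label{lem:shift}
The first return map, on the set of points of $R$ which return infinitely often in both time directions, is conjugate to the full shift on $\cW^\Z$. If $\cW\ne\emptyset$, then $R$ contains a periodic point, the lengths of the loops have greatest common divisor $1$, and there are at least two loops.
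\end{lemma}

\begin{proof}
Let $z$ be the splice of $x,y\in R$. By \eqref{eq:stop}, $\ell_k(z)=\ell_k(x)$ for $k\le0$ and $\ell_k(z)=\ell_k(y)$ for $k\ge0$. Hence $z\in R$. The same identities show that $T^{-n}z\in R$ whenever $n>0$ and $T^{-n}x\in R$.

Next, if $x$ and $T^nx$ lie in $R$, then
\begin{equation}\label{eq:inside}
\ell_k(x)\le m+\min\{|k|,|n-k|\}\qquad\text{for all }k.
\end{equation}
For $0<j<n$, the condition $\ell_k(x)\le m+|k-j|$ is therefore automatic when $k\notin[0,n]$. The remaining $\ell_k(x)$ are determined by the letters on $[-m,n+m]$. So these letters determine the intermediate visits to $R$. It follows that repeated splicing realizes any finite sequence of loops. Bi-infinite sequences are realized by compactness, and uniquely by \textbf{(H1)}.

A constant sequence of loops gives a point $y\in R$ of some period $p$. Apply \textbf{(H5)} with $x=y$. By \eqref{eq:stop}, $\ell$ is bounded along the resulting orbit, and $T^{-ip}z$ and $T^{n+ip}z$ lie in $R$ for large $i$. Thus the greatest common divisor divides every large $n$. If there were only one loop it would have length $1$, contradicting \eqref{eq:nofix}.
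\end{proof}

\begin{lemma}\label{lem:dist}
There are $C>0$ and $\rho<1$ such that, if $x,y,T^nx,T^ny\in R$ and $x\sim_{[-m-j,n+m+j]}y$ with $j\ge0$, then $|S_n\psi(x)-S_n\psi(y)|\le C\rho^j$.
\end{lemma}

\begin{proof}
For $0\le k<n$, let $i=m+\min\{k,n-k\}$. By \eqref{eq:ell} and \eqref{eq:inside}, $\cos\vf_k\ge\theta^i$ for both trajectories, while $d(x_k,y_k)\le C\theta^{4(i+j)}$. So the values of $\log\cos\vf_k$ differ by at most $C\theta^{3i+4j}$. The values of $g$ differ by at most $C\rho^{i+j}$. It remains to sum over $k$.
\end{proof}

\subsection{Transfer operators}\label{sec:transfer}

We recall the thermodynamic formalism of full shifts \cite{BS,MU,Sa,PSZ}. Suppose that $\Phi:\cW^\Z\to\R$ satisfies $|\Phi(\omega)-\Phi(\omega')|\le C\rho^j$ whenever $j\ge0$ and $\omega_i=\omega_i'$ for $|i|\le j$. Let $\cP(\Phi)$ be the supremum of $h_\nu+\int\Phi\,d\nu$ over invariant measures which use finitely many symbols. Then $\cP(\Phi)<\infty$ if and only if $\sum_w\sup_{[w]}e^\Phi<\infty$, and in this case the following hold.

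\begin{itemize}
\item[(F1)] Adding to $\Phi$ the coboundary of a bounded H\"older function, which depends linearly on $\Phi$, gives a function $\Phi^+$ on $\cW^\N$. The operator
\[
\cL_\Phi F(\omega)=\sum_{w\in\cW}e^{\Phi^+(w\omega)}F(w\omega)
\]
has a spectral gap on bounded H\"older functions, with simple leading eigenvalue $e^{\cP(\Phi)}$.
\item[(F2)] There is a unique invariant Gibbs measure. It gives each cylinder of $k$ symbols a mass uniformly comparable to $\exp(S_k\Phi-k\cP(\Phi))$, evaluated at any point of the cylinder. Every invariant probability $\nu$ with $\Phi\in L^1(\nu)$ and $h_\nu+\int\Phi\,d\nu=\cP(\Phi)$ is equal to it.
\end{itemize}

By Lemma~\ref{lem:dist}, the induced potential $\Psi=S_{\sn}\psi$ has the required regularity.

\begin{lemma}\label{lem:gibbs}
If an ergodic equilibrium state $\mu$ charges the base $R$, then $\cP(\Psi-P\sn)=0$, and $\mu(\,\cdot\mid R)$ is the Gibbs measure of $\Psi-P\sn$.
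\end{lemma}

\begin{proof}
By the formulas of Abramov and Kac, an invariant measure on $\cW^\Z$ with $\int\sn<\infty$ is induced by a $T$-invariant probability $\nu$, and its free energy for $\Psi-P\sn$ is $(h_\nu+\int\psi\,d\nu-P)\int\sn$. This is never positive, and it vanishes for $\nu=\mu$. Hence $\cP(\Psi-P\sn)\le0$, with equality by the variational principle for full shifts. Now apply (F2).
\end{proof}

\section{Proof of Theorem~\ref{thm:gap}}\label{sec:gap}

If $P=\beta$, a measure attaining $\beta$ is an equilibrium state of zero entropy. This proves the converse statement. For the rest of this section we assume that $\gamma_0:=(P-\beta)/2$ is positive.

\subsection{The cost of approaching a singularity}

\begin{lemma}\label{lem:cost}
There are $b\in(0,1)$ and $C>0$ with the following property. Let $q\ge1$ and $p=\lfloor bq\rfloor$. Let $E$ be the set of $x\in X$ with $\ell(x)\ge q$ and with prescribed letters on $[-q,0]$. Then $Z_p(TE)\le Ce^{(P-\gamma_0)p}$.
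\end{lemma}

\begin{proof}
With $t$ and $g$ as in \eqref{eq:pot}, choose $K>0$ such that $\#\cA\cdot e^{|g|_\infty-tK}\le e^\beta$. The points of $E$ with $\prod_{j=1}^p\cos\vf_j<e^{-Kp}$ contribute at most $e^{\beta p}$.

By \eqref{eq:ell} and \textbf{(H2)}, the remaining points fall into at most $C$ classes, within each of which $d(x_0,y_0)\le C\theta^q$. Choose $b$ so small that $C^{p+1}e^{2Kp}\theta^q=o(e^{-4Kp})$ as $q\to\infty$. For large $q$, and $x,y$ in the same class, \textbf{(H3)} then gives inductively
\[
a_{j-1}(x)=a_{j-1}(y),\qquad d(x_j,y_j)\le C^{p+1}e^{2Kp}\theta^q,\qquad 1\le j\le p.
\]
In particular $x\sim_{[1,p-1]}y$. Each class therefore contributes at most $\#\cA\cdot\max e^{S_p\psi}$, which is bounded by $Ce^{(\beta+\gamma_0)p}$ by Lemma~\ref{lem:vp}. Small values of $q$ are absorbed in $C$.
\end{proof}

An interval of integers $[k-q,k+q]$ is \emph{$N$-deep} for $x$ if $N\le q\le\ell_k(x)$. Let $E_n(N,\ve)$ be the set of $x\in X$ which have disjoint $N$-deep intervals inside $[0,n)$ of total length at least $\ve n$.

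\begin{proposition}\label{prop:deep}
For each $\ve>0$ there is $N$ such that $\limsup\frac1n\log Z_n(E_n(N,\ve))<P$.
\end{proposition}

\begin{proof}
There are at most $n/N$ intervals, so their endpoints can be chosen in at most $e^{\ve_Nn}$ ways, where $\ve_N\to0$ as $N\to\infty$. Fix a choice $[k_i-q_i,k_i+q_i]$, and mark the blocks $(k_i,k_i+\lfloor bq_i\rfloor]$. For large $N$ these have total length at least $b\ve n/4$.

We bound $e^{S_n\psi}$ by a product of suprema, one for each marked block and one for each complementary block. For a complementary block, we take the supremum over all points having the given letters on that block. For a marked block, we also prescribe the letters on $[k_i-q_i,k_i]$ and require $\ell_{k_i}\ge q_i$. Each factor depends only on letters up to the end of its block, so we may sum over the blocks from last to first. Marked blocks are estimated by Lemma~\ref{lem:cost}. For any $\eta>0$, a complementary block of length $j$ contributes at most $Z_j\le C_\eta e^{(P+\eta)j}$. Hence
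\[
Z_n(E_n(N,\ve))\le e^{\ve_Nn}\,(CC_\eta)^{1+n/N}\,e^{(P+\eta)n-\gamma_0b\ve n/4}.
\]
Take $\eta=\gamma_0b\ve/8$, and then take $N$ large.
\end{proof}

We shall use twice the fact that a finite family of intervals has a disjoint subfamily covering at least half of its union.

\subsection{Uniqueness}

\begin{lemma}\label{lem:charge}
Every ergodic equilibrium state $\mu$ charges every base which contains a periodic point.
\end{lemma}

\begin{proof}
We first show that $\mu$ charges some base. Let $N$ be given by Proposition~\ref{prop:deep} for $\ve=1/5$. If $\mu(R_m)=0$ for all $m$, then almost every $x$ has $\ell_k(x)\ge N+|k|$ for some $k$, so that $0$ lies in an $N$-deep interval. For some $L$, with probability greater than $1/2$ this interval can be taken of length at most $L$. The ergodic theorem gives $\mu(E_n(N,1/5))\to1$, which contradicts Lemma~\ref{lem:vp}.

Choose a periodic point $x$ in a base charged by $\mu$. By Lemma~\ref{lem:gibbs}, all cylinders of loops have positive measure. Hence $\mu$ charges $R'=R_{m'}(x)$ for all large $m'$.

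Now let $R=R_m(y)$, where $y\in R$ is periodic. By \textbf{(H5)} there are orbits in $M'$ from $x$ to $y$ and from $y$ to $x$. Fix $m'$ larger than all values of $\ell$ along them. Given $L$, splice these two orbits at a time when both agree with $y$ on $[-L-m',L+m']$. We obtain $z$ such that
\[
z\sim_{[-L-m',L+m']}y,\qquad\sup_k\ell_k(z)\le m',\qquad T^{-n_-}z,\ T^{n_+}z\in R'\quad\text{for some }n_\pm\ge L.
\]
Let $F$ be the set of points which run through the same loops of $R'$ as $z$ during $[-n_-,n_+]$, and whose $j$th loops before and after this interval have length at most $j+L_0$, for all $j\ge1$. Since $\sn$ is integrable, the Gibbs property gives $\mu(F)>0$ for some $L_0$ independent of $L$.

On $F$ we have $\ell_k=\ell_k(y)$ for $|k|\le L$, and $\ell_k\le m'$ for $k\in[-n_-,n_+]$. If $k$ belongs to the $j$th outer loop, then $|k|\ge L+j-1$, and $\ell_k\le m'+j+L_0$ by \eqref{eq:inside}. Thus $F\subset R$ once $L>m'+L_0$.
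\end{proof}

Fix a base $R=R_m(y)$ containing a periodic point. By Lemmas~\ref{lem:charge} and~\ref{lem:gibbs}, all ergodic equilibrium states induce the same measure on $R$. There is therefore a unique equilibrium state $\mu=\mu_\psi$. It is carried by $M'$, and $h_\mu\ge P-\beta>0$.

By \eqref{eq:dist} and the Borel--Cantelli lemma, $\mu_0$-almost every $x$ lies in $R_{m'}$ for all large $m'$. By Poincar\'e recurrence, each of the bases $R_{m'}(x)$ then has a loop. These bases shrink to $x$, so $\mu$ has full support.

\subsection{Exponential tails and analyticity}

\begin{lemma}\label{lem:tail}
There is $\kappa>0$ such that $\sum_{\sn(w)=n}\sup_{[w]}e^{\Psi}\le Ce^{(P-\kappa)n}$ for all $n$.
\end{lemma}

\begin{proof}
Let $\ve=\mu(R)/4$, and take $N$ from Proposition~\ref{prop:deep}. The set
\[
U=\{x\in X: x\sim_{[-m,m]}y,\ \ell_k(x)\le m+|k|\text{ for }|k|\le N\}
\]
contains $R$, and it is open and closed. The sum in question is at most $Z_n(A_n)$, where $A_n\subset R$ is the set of points with first return time $n$.

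Let $A_n'$ be the subset on which $S_n1_U\le3\ve n$. For $s>0$ we have $Z_n(A'_n)\le e^{3\ve sn}Z_n(\psi-s1_U)$. If $\nu_s$ is an equilibrium state for $\psi-s1_U$, then $P(\psi-s1_U)\le P-s\nu_s(U)$. By semicontinuity and uniqueness, $\nu_s(U)\to\mu(U)\ge4\ve$ as $s\to0$. Hence $Z_n(A_n')$ grows at a rate smaller than $P$.

If $x\in A_n\setminus A'_n$, there are at least $3\ve n-1$ times $j\in(0,n)$ with $T^jx\in U\setminus R$. For each of them there is $k$ with $q:=|k-j|>N$ and $\ell_k(x)>m+q$. By \eqref{eq:inside}, $q<\min\{|k|,|n-k|\}$. So $[k-q,k+q]$ is an $N$-deep interval inside $(0,n)$ which contains $j$. For large $n$ we conclude that $x\in E_n(N,\ve)$, and Proposition~\ref{prop:deep} applies.
\end{proof}

Thus $\mu(\sn>n\mid R)\le Ce^{-\kappa n}$. By \eqref{eq:dist}, \eqref{eq:ell} and \eqref{eq:inside}, the sum of $|\log d(\cdot,\cS)|$ along a loop is at most $C\sn^2$. This completes the proof of item (1).

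We have represented $(T,\mu)$ as a tower over a full shift with a Gibbs measure. The return time has exponential tails and greatest common divisor $1$, and admissible functions are H\"older continuous on the tower. For such towers, exponential decay of correlations and the central limit theorem are Young's theorems \cite{Y}; see \cite{PSZ} for the setting of equilibrium states. This proves item (2).

For item (3), put $\zeta=(s,a)$ and $\psi_\zeta=\psi+s\log\cos\vf_0+\sum a_if_i$. Consider the operators $\cL_{\zeta,p}$ associated with $\Psi_\zeta-(P+p)\sn$, for small complex $\zeta$ and $p$. Write $\Psi=-tH+G$, where $H=-S_\sn\log\cos\vf_0\ge0$ and $G=S_\sn g$. For $0<\eta<t$ we have $e^{\Psi+\eta H}=(e^\Psi)^{1-\eta/t}(e^G)^{\eta/t}$. H\"older's inequality and Lemma~\ref{lem:tail} give
\[
\sum_{\sn(w)=n}\sup_{[w]}e^{\Psi+\eta H}\le\big(Ce^{(P-\kappa)n}\big)^{1-\eta/t}\,C^{n\eta/t}\le Ce^{(P-\kappa/2)n}
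\]
if $\eta$ is small. Each term of the series defining $\cL_{\zeta,p}$ is an entire function of $(\zeta,p)$. By this estimate and Lemma~\ref{lem:dist}, the series converges in operator norm, uniformly near the origin. So $\cL_{\zeta,p}$ is an analytic family.

By (F1), its leading eigenvalue $\lambda(\zeta,p)$ is analytic near the origin, where $\lambda=1$ and $\partial_p\lambda=-1/\mu(R)\ne0$. For real $\zeta$, the functions $P(\psi_\zeta)$ and $\beta(\psi_\zeta)$ are finite and convex, hence continuous. So $\psi_\zeta$ has a pressure gap for small $\zeta$, and Lemmas~\ref{lem:charge} and~\ref{lem:gibbs} give $\lambda(\zeta,P(\psi_\zeta)-P)=1$. The implicit function theorem concludes the proof. \qed

\section{Proof of Theorem~\ref{thm:geo}}\label{sec:geo}

The next proposition is our tool for verifying the pressure gap.

\begin{proposition}\label{prop:ifs}
Let $\psi$ be a potential, and let $\nu$ be an ergodic measure with $\psi\in L^1(\nu)$. If $\nu(R_m)>0$ for some $m$, then $P(\psi)>\int\psi\,d\nu$.
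\end{proposition}

\begin{proof}
We may assume that $\int\psi\,d\nu=0$. Choose a base $R$ charged by $\nu$. Then $\Psi$ has mean zero for the ergodic measure $\nu(\,\cdot\mid R)$. The ergodic sums of such a function almost surely return infinitely often to every neighborhood of $0$ \cite{At}. So there is a sequence of loops $\omega=(w_i)$ with $S_j\Psi(\omega)\ge-1$ for infinitely many $j$.

Fix two distinct loops, using Lemma~\ref{lem:shift}. For each such $j$, let $u_j$ be one of these two which differs from $w_j$, and put $U_j=w_0\cdots w_{j-1}u_j$. None of the blocks $U_j$ is a prefix of another. By Lemma~\ref{lem:dist}, the sum of $\Psi$ along any occurrence of $U_j$ is at least $-C_1$, with $C_1$ independent of $j$.

Select $I>e^{C_1}$ of these blocks, and let $L$ be the largest of their durations. The $I^k$ concatenations of $k$ blocks are distinct sequences of loops. Those of equal duration $n$ have distinct letters on $[0,n)$, because these letters determine the visits to $R$. Therefore
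\[
\sum_{n=k}^{kL}Z_n\ge(Ie^{-C_1})^k\qquad\text{for all }k,
\]
which forces $P(\psi)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geo}]
The function
\[
P(t)+t\chi_{\min}=\sup_\nu\Big\{h_\nu-t\Big(\int\log J\,d\nu-\chi_{\min}\Big)\Big\}
\]
is nonnegative, nonincreasing, bounded and continuous on $(0,\infty)$. Let $t_c$ be the supremum of the set where it is positive. Items (1) and (2) follow from Theorem~\ref{thm:gap}.

By \eqref{eq:J}, the product $\prod_{k=0}^{n-1}J\circ T^k$ is the first component of $A_{n-1}\cdots A_0\binom1{B_0}$, where
\[
A_k=\begin{pmatrix}1+2\tau_k\cK_k/\cos\vf_k&\tau_k\\2\cK_k/\cos\vf_k&1\end{pmatrix}
\ \ge\ A_{\min}=\begin{pmatrix}\Lambda&\tau_{\min}\\2\cK_{\min}&1\end{pmatrix}
\]
entrywise. The leading eigenvalue $\Lambda_*$ of $A_{\min}$ exceeds $\Lambda$. Thus $\chi_{\min}\ge\log\Lambda_*>\log\Lambda$. Since $P$ dominates the pressure of \cite{BD2}, it follows that $t_*<\infty$ and $P(t_*)\ge-t_*\log\Lambda>-t_*\chi_{\min}$. Hence $t_c>t_*$.

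A periodic orbit without tangencies lies in some $R_m$. If it attains $\chi_{\min}$, Proposition~\ref{prop:ifs} gives $P(t)>-t\chi_{\min}$ for all $t>0$. Finally, a shortest segment between two scatterers is an orbit of period two which touches no third scatterer. For congruent disks it has $A_k=A_{\min}$, so it attains $\chi_{\min}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:typical}}\label{sec:typical}

We label boundary points, modulo $\Z^2$, by the angle $p\in\Sigma$ of their outer normal $\bn(p)$. Up to a lattice vector, the point with label $p$ is
\begin{equation}\label{eq:supp}
\mathbf q_\fh(p)=\fh(p)\bn(p)+\fh'(p)\bn(p)^\perp,\qquad\text{and}\qquad\mathbf q_\fh'=\cK^{-1}\bn^\perp.
\end{equation}
We need to know that a tangency can be undone at nonzero speed by varying $\fh$. This is not obvious, because the trajectory may also be reflected at the point of tangency, and then it moves together with the boundary. We first exclude the configurations in which the two motions could cancel.

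\subsection{Multiple visits to a point of tangency}

\begin{lemma}\label{lem:triple}
Let $\cN_0$ be the set of tables having a trajectory which is tangent to the boundary at a point with some label $p$, and which has two nontangential reflections with the same label. Then $\cN_0$ is negligible.
\end{lemma}

\begin{proof}
Declare the tangency a vertex. Keep the part $q_0,\dots,q_n$ of the trajectory between the first and last of the three visits, and let $q_j$ be the middle visit. Reversing time if necessary, the tangency is $q_0$ or $q_j$. Let $p^1=p,p^2,\dots,p^s$ be the distinct labels which occur, and put $Q^i=\mathbf q_\fh(p^i)$. Then $q_k=Q^{i(k)}+z_k$ with $z_k\in\Z^2$, and $i(k+1)\ne i(k)$ by \eqref{eq:nofix}. There are countably many such patterns, so we fix one.

Every label occurs at an interior vertex $q_k$, $0<k<n$. Choosing one occurrence for each label, the law of reflection gives $s$ equations
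\begin{equation}\label{eq:normals}
2p^{i(k)}=\arg(q_{k+1}-q_k)+\arg(q_{k-1}-q_k)\pmod{2\pi}.
\end{equation}
They determine the labels locally as smooth functions of $(Q^1,\dots,Q^s)$. There is also a relation among the positions alone. Put $\bv_\pm=q_{j\pm1}-q_j$ and $\bv_0=q_1-q_0$. According as the tangency is $q_j$ or $q_0$, we have
\begin{equation}\label{eq:extra}
\arg\bv_+-\arg\bv_-=\pi\qquad\text{or}\qquad\arg\bv_++\arg\bv_--2\arg\bv_0=\pi\pmod{2\pi}.
\end{equation}

Regard the $Q^i$ as free variables in the connected open subset of $\R^{2s}$ where $q_{k+1}\ne q_k$ for all $k$. The left sides of \eqref{eq:extra} are analytic, and we claim that they are not constant. Keep $Q^2,\dots,Q^s$ at their actual values, so that each of the three vectors is a constant minus $Q^1$. In the first case $\bv_+\ne\bv_-$, and in the second $\bv_0\ne\bv_\pm$. When $Q^1$ goes around a small circle centered at the zero of $\bv_+$, respectively $\bv_0$, the left side has nonzero winding number. This proves the claim.

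Consequently \eqref{eq:normals} and \eqref{eq:extra} confine $(p^i,Q^i)_{i\le s}$ to a countable union of submanifolds of $(\Sigma\times\R^2)^s$ of codimension at least $s+1$. For $K$ large in terms of $s$, Hermite interpolation shows that
\[
(p^1,\dots,p^s,f)\mapsto\big(p^i,\mathbf q_{\fh+f}(p^i)\big)_{i\le s},\qquad f\in V_K,
\]
is a submersion wherever the $p^i$ are distinct. The preimages of our submanifolds have dimension at most $K-1$, so their projections to $V_K$ are null. The set of tables for which the equations have a solution with distinct labels is an $F_\sigma$ set, and we have shown that it is $K$-null.
\end{proof}

\subsection{Transversality}

Let $x$ be a trajectory with labels $p_k$, and let $\bu_k=(\cos\vartheta_k,\sin\vartheta_k)$ be the direction of its $k$th flight. These satisfy
\begin{equation}\label{eq:traj}
2p_k=\vartheta_{k-1}+\vartheta_k+\pi\pmod{2\pi},\qquad\langle q_{k+1}-q_k,\bu_k^\perp\rangle=0.
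\end{equation}
We choose the sign of $\vf_k$ so that $\bu_k=\cos\vf_k\,\bn_k+\sin\vf_k\,\bn_k^\perp$, where $\bn_k=\bn(p_k)$. Then $\bu_{k-1}=-\cos\vf_k\,\bn_k+\sin\vf_k\,\bn_k^\perp$.

We linearize \eqref{eq:traj} with respect to a variation $f$ of $\fh$. Call $f_k=f(p_k)$ and $f'_k=f'(p_k)$ the \emph{data} at the $k$th vertex. By \eqref{eq:supp}, $\dot q_k=f_k\bn_k+(f_k'+\dot p_k/\cK_k)\bn_k^\perp$. Put $v_k=(-1)^k\dot\vartheta_k$ and $w_k=\cos\vf_k/(2\cK_k)\ge0$. Let $Y$ be the function of arclength along the trajectory which measures the displacement of the $k$th flight in the direction $(-1)^k\bu_k^\perp$. It is affine with slope $v_k$ on that flight, and its one-sided limits at the $k$th vertex are
\begin{equation}\label{eq:jump}
Y_k^\pm=w_k(v_k-v_{k-1})+(-1)^k\big(f'_k\cos\vf_k\mp f_k\sin\vf_k\big).
\end{equation}
The linearized equations are $Y_{k+1}^--Y_k^+=\tau_kv_k$, that is,
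\begin{equation}\label{eq:lin}
(\tau_k+w_k+w_{k+1})v_k-w_kv_{k-1}-w_{k+1}v_{k+1}=F_k,
\end{equation}
where $F_k$ is linear in the data at $k$ and $k+1$, with bounded coefficients. This system is uniformly diagonally dominant, even at grazing collisions. For arbitrary bounded data, it has a unique bounded solution given by a Neumann series.

Let $O$ be a third scatterer at distance $D_O<\tau_{\min}/2$ from the flight $[q_0,q_1]$. Let $p=\vartheta_0\pm\pi/2$ be the label of its nearest point, and let $s_*$ be the nearest point of the flight, which is an interior point. Then $D_O=\langle q_0,\bn(p)\rangle-\fh_O(p)$, where $\fh_O$ is the support function of $O$. Its first variation is
\begin{equation}\label{eq:Ddot}
\dot D(f)=\pm Y(s_*)-f(p)=\sum_{k\in\Z}(c_kf_k+c_k'f'_k)-f(p).
\end{equation}
By the Neumann series, $c_k$ and $c_k'$ decay exponentially in $|k|$, locally uniformly in the table, and they depend continuously on the table and the trajectory.

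\begin{lemma}\label{lem:nondeg}
If $\fh\notin\cN_0$ and $D_O=0$, then $\dot D(e_j)\ne0$ for some $j$.
\end{lemma}

\begin{proof}
Suppose not. Then the distributional derivative of the measure $\sum c_k'\delta_{p_k}$ is the finite measure $\sum c_k\delta_{p_k}-\delta_p$. The former is therefore absolutely continuous. Since it is atomic, both measures vanish, and in particular
\begin{equation}\label{eq:balance}
\sum_{p_k=p}c'_k=0,\qquad\sum_{p_k=p}c_k=1.
\end{equation}
We use the following consequence of \eqref{eq:jump}: the function $|Y|$ is convex on any open interval on which the data vanish. On a half-line of this kind it is bounded, so it does not increase toward infinity.

At a tangential vertex $c_k'=0$. Since $\fh\notin\cN_0$, there is at most one nontangential vertex $i$ with $p_i=p$. If it exists, then $c'_i=0$ by \eqref{eq:balance}, and we claim that $c_i=0$ too. By symmetry assume $i\ge1$. Consider the solution whose only nonzero datum is $f_i'=1$. It vanishes at $s_*$, hence on the half-line before $s_*$, and hence on the whole flight $[q_0,q_1]$. Suppose that $w_k>0$ for $0<k<i$. Then \eqref{eq:jump} shows that $Y$ vanishes up to the vertex $i$. So $Y_i^+=Y_i^-=0$, and $Y$ vanishes afterwards as well. Now \eqref{eq:jump} gives $\cos\vf_i=0$, a contradiction. Thus $w_k=0$ for some $0<k<i$. Every solution with data only at $i$ vanishes at this vertex, and therefore before it. This proves the claim.

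It follows that $|Y(s_*)|=1$ for the solution with $f_k=1$ at the tangential vertices labelled $p$, and all other data zero. Let $I$ be the maximal open interval around $s_*$ without tangential vertices. We have $I\ne\R$, since $Y\ne0$. At a finite endpoint of $I$, \eqref{eq:jump} gives $|Y|=1$ if the label is $p$, and $Y=0$ otherwise. By convexity, $|Y|\equiv1$ on $I$. A vertex inside $I$ would have $Y_k^\pm=w_k(v_k-v_{k-1})=0$, so there is none. Thus $I$ is a single flight, both of whose ends have label $p$. This contradicts \eqref{eq:nofix}.
\end{proof}

Given $\eta>0$, partition the circle into finitely many arcs of length at most $\eta$. The \emph{$\eta$-itinerary} of a trajectory records, at each time $k$, the pair $a_k$ and the arcs containing $p_k$ and $\vartheta_k$. Nearby tables share a finite alphabet for these itineraries.

\begin{lemma}\label{lem:measure}
Each table in $\cQ\setminus\cN_0$ has a neighborhood $U$, and constants $K,C,\eta>0$ and $\rho<1$, with the following property. Fix an $\eta$-itinerary on $[-n,n]$, and let $\ve>0$. The set of $\fh\in U$ which have a trajectory $x$ with this itinerary and $D(x)\le\ve$ is closed in $U$. It meets each translate of $V_K$ in a set of measure at most $C(\ve+\rho^n)$.
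\end{lemma}

\begin{proof}
Limits of trajectories of converging tables are trajectories, which gives closedness. By the same compactness and Lemma~\ref{lem:nondeg}, there are $K$, $c_*>0$ and $U$ such that $\max_{j\le K}|\dot D(e_j)|\ge c_*$ whenever $\fh\in U$ and $D_O\le c_*$. We may assume that $\ve\le c_*$. Divide our set into boundedly many parts, according to $O$ and an index $j\le K$ with $|\dot D(e_j)|\ge c_*$.

Let $\fh$ and $\tilde\fh=\fh+ue_j$ belong to the same part, with trajectories $x$ and $\tilde x$. After $\eta$ has been chosen, we shrink $U$ so that $|u|\le\eta$. Let $v_k$ solve \eqref{eq:lin} along $x$ for $f=e_j$, and put
\[
\Delta_k=(-1)^k(\tilde\vartheta_k-\vartheta_k)-uv_k,\qquad\bar\Delta_k=\max_{|i-k|\le1}|\Delta_i|.
\]
Corresponding angles of $x$ and $\tilde x$ differ by at most $\eta$. Hence the first equation in \eqref{eq:traj} holds for their differences without reduction modulo $2\pi$. The second equation is $C^2$ in the angles and in $u$. By Taylor's formula, for $|k|<n$ the sequence $\Delta$ satisfies \eqref{eq:lin} with right side $O(\eta(\bar\Delta_k+|u|))$. For small $\eta$, diagonal dominance gives
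\[
|\Delta_k|\le\rho\bar\Delta_k+C\eta|u|,\qquad|k|<n,
\]
with $\rho<1$ and $C$ independent of $\eta$. Iterating, $\bar\Delta_0\le C(\rho^n+\eta|u|)$. Therefore
\[
\big|\tilde D_O-D_O-u\dot D(e_j)\big|\le C(\rho^n+\eta|u|).
\]
Choose $\eta$ with $C\eta\le c_*/2$. Then $|u|\le C(\ve+\rho^n)$. So each part meets every line parallel to $e_j$ in a set of at most this diameter, and Fubini's theorem finishes the proof.
\end{proof}

\subsection{Measures of zero entropy}

Cover $\cQ\setminus\cN_0$ by countably many neighborhoods $U$ as in Lemma~\ref{lem:measure}. For each $U$ and each rational $\kappa>0$, choose $\ve>0$ with $2^\ve\max\{e^{-\kappa},\rho\}<1$. Let $\mathcal I_n$ be the set of $\eta$-itineraries of length $2n+1$ whose Kolmogorov complexity is at most $\ve n$. It has at most $2^{\ve n+1}$ elements. We use Brudno's theorem \cite{Br}: for an ergodic process on a finite alphabet with zero entropy, the complexity of the first $n$ symbols is almost surely $o(n)$.

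Let $G_n$ be the set of $\fh\in U$ having a trajectory with $D\le e^{-\kappa n}$ whose itinerary on $[-n,n]$ belongs to $\mathcal I_n$. By Lemma~\ref{lem:measure} and the Borel--Cantelli lemma, $\limsup G_n$ is $K$-null. Let $\cN$ be the union of $\cN_0$ and all these sets. It is negligible.

\begin{proposition}\label{prop:slow}
Let $\fh\in\cQ\setminus\cN$. Let $\nu$ be an ergodic measure on $\Omega$ with zero entropy and $\log\cos\vf_0\in L^1(\nu)$. Then $\nu(R_m)>0$ for some $m$.
\end{proposition}

\begin{proof}
Take $U\ni\fh$ from the cover, and $\kappa$ with $e^{-\kappa}>\theta$. For almost every $x$, the $\eta$-itineraries on $[0,2n]$ and $[-2n,0]$ lie in $\mathcal I_n$ for all large $n$. Since $\fh\notin\limsup G_n$, we have $D(T^kx)>e^{-\kappa|k|}$ for large $|k|$. By the ergodic theorem, $\log\cos\vf_k=o(|k|)$. Hence $\delta(T^kx)\ge e^{-\kappa|k|}$ for large $|k|$. By recurrence this implies $\nu(\delta=0)=0$. Now \eqref{eq:ell} shows that, almost surely, all $\ell_k$ are finite and $\ell_k\le|k|$ for large $|k|$. Thus $\nu(\bigcup_mR_m)=1$.
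\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
Let $\fh\in\cQ\setminus\cN$, let $\psi$ be a potential, and let $\nu$ be an ergodic measure attaining $\beta(\psi)$. If $h_\nu>0$, then $P(\psi)\ge h_\nu+\beta(\psi)>\beta(\psi)$. If $h_\nu=0$, note that $\log\cos\vf_0$ is integrable, because $t>0$ and $\beta(\psi)$ is finite. Propositions~\ref{prop:slow} and~\ref{prop:ifs} then give $P(\psi)>\beta(\psi)$.

For the last statement, fix $t$ and $\fh\in\cQ\setminus\cN$. Our arguments have used only that $X$ is closed, invariant and contains $M'$. They therefore apply to the quantities $P_\Omega$ and $\beta_\Omega$ defined for $-t\log J$ using all of $\Omega$, and give $P_\Omega>\beta_\Omega$. By Lemma~\ref{lem:gibbs}, some measure which uses finitely many loops has free energy greater than $\beta_\Omega$. This measure lives on a compact hyperbolic set disjoint from $\cS$. By structural stability it persists for nearby tables, with the same entropy and nearly the same exponent. On the other hand, $\beta_\Omega=\inf_n\frac1n\max_\Omega S_n(-t\log J)$ is upper semicontinuous in the table, and $\beta\le\beta_\Omega$. Hence $t_c>t$ in a neighborhood of $\fh$. Since $\cQ\setminus\cN$ is dense, $t_c>t$ on an open dense set. We intersect these sets over $t\in\N$.
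\end{proof}

\section{Proof of Theorem~\ref{thm:moment}}\label{sec:moment}

Put $\tilde\psi=\psi+a\cdot f$, $P=P(\psi)$ and $\tilde P=P(\tilde\psi)$. Both potentials have a pressure gap, so $\tilde P$ is analytic in $a$ by Theorem~\ref{thm:gap}. Fix a base $R$ containing a periodic point.

For the lower bound, we compare the two Gibbs measures on sequences of loops of total length $n$. This gives
\[
\mu_\psi\big(e^{a\cdot S_nf}\big)\ge c\,e^{(\tilde P-P)n}\mu_{\tilde\psi}(R\cap T^{-n}R),
\]
and the last factor tends to $\mu_{\tilde\psi}(R)^2>0$ by mixing.

For the upper bound, let $-i\le0$ and $n+j\ge n$ be the visits to $R$ with $i$ and $j$ minimal. By Lemma~\ref{lem:tail}, the set where $\max\{i,j\}>Ln$ has measure at most $Ce^{-\kappa Ln}$. Since $f$ is bounded, its contribution is $O(e^{(\tilde P-P)n})$ if $L$ is large. For fixed $i,j\le Ln$, the Gibbs property bounds the contribution by
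\[
Ce^{-P(i+n+j)}Z_i(\psi)\,Z_n(\tilde\psi)\,Z_j(\psi)\le e^{(\tilde P-P)n+o(n)},
\]
uniformly in $i$ and $j$. Summing over $i$ and $j$ yields $e(a)=\tilde P-P$.

Finally, $\mu_0$ is the unique equilibrium state for $-\log J^uT$ among measures on $M'$ \cite[Theorem 1.1]{BD2}. Since $\mu_{-\log J}$ is carried by $M'$, the two measures coincide. \qed

\appendix
\section{Geometric Estimates}\label{app}

We use the following facts from \cite[Chapter 4]{CM}. The derivative of a flight sends vectors with $dr\,d\vf\ge0$ into the unstable cone $\cK_{\min}\le d\vf/dr\le\cK_{\max}+1/\tau_{\min}$. Along $n$ flights it expands them by at least $c\Lambda^n$. These statements concern only the scatterers which are hit, and they remain true when all others are ignored. The set $\cS$ is a finite union of arcs, each of which is the graph of a nonincreasing function $\vf(r)$.

\subsection{Proof of \eqref{eq:dist}}
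The line of the flight $[q_0,q_1]$ penetrates its target to a depth comparable to $\cos^2\vf_1$, and the flight misses the other scatterers by $D(x)$. A perturbation of $x_0$ of size $c\delta(x)^2$ therefore creates no tangency. Conversely, all other scatterers are at distance at least $\tau_{\min}$ from $q_0$. So a tangency is reached by changing $\vf_0$ by at most $C\delta(x)$.

\subsection{Proof of (H1) and (H2)}
For a pair $a=(\Gamma,\Gamma')$, let $T_a$ be the collision map from $\Gamma$ to $\Gamma'$ with all other scatterers removed. Its domain has the form $\{r\in I_a,\ \vf^-(r)\le\vf\le\vf^+(r)\}$, where $I_a$ is the visibility arc and $\vf^\pm$ are nonincreasing. Consequently, a nondecreasing curve over $I_a$ lies in the domain as soon as its endpoints do.

Let $x\sim_{[-n,n]}y$. Join $x_0$ to $y_0$ by a segment over the arc specified by their common letter. Suppose that its slope is nonnegative or infinite. Then $T_{a_0}$ maps it to an unstable curve from $x_1$ to $y_1$. This curve lies over the arc specified by the next letter, so we can continue for $n$ steps. Unstable curves have bounded length, and thus $d(x_0,y_0)\le C\Lambda^{-n}$. If the slope is negative, we argue in the same way in the past. The same bound holds for $d(x_1,y_1)$. Since $\delta$ is a Lipschitz function of $(x_0,x_1)$ for fixed $a_0$, this proves \textbf{(H1)}.

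For \textbf{(H2)}, we may assume that $\eta$ is small. Divide $\cS$ into finitely many short nonincreasing arcs. By \eqref{eq:dist}, it suffices to consider $x\sim_{[-n,0]}y$ with $x_0$ and $y_0$ within $C\eta$ of the same arc. If the segment from $x_{-1}$ to $y_{-1}$ has nonnegative or infinite slope, then $x_0$ and $y_0$ lie on an unstable curve. Its slope is at least $\cK_{\min}$, so $d(x_0,y_0)\le C\eta$. Otherwise $d(x_{-1},y_{-1})\le C\Lambda^{-n}$ as above. The maps $T_a$ are $1/2$-H\"older continuous, so $d(x_0,y_0)\le C\Lambda^{-n/2}=C\theta^{4n}$.

\subsection{Proof of (H3)}
By symmetry assume that $\tau_0(x)\le\tau_0(y)$. Let $\Gamma'$ be the scatterer containing $q_1(x)$. The ray of $x$ penetrates $\Gamma'$ to a depth comparable to $\cos^2\vf_1(x)\ge\gamma^2$. If $c$ is small, the ray of $y$ therefore also enters the interior of $\Gamma'$, at a point within $C\gamma^{-1}d(x_0,y_0)$ of $q_1(x)$. The flight of $y$ ends no later than this point, and it is at least as long as the flight of $x$. Its endpoint is thus at distance less than $\tau_{\min}$ from $q_1(x)$. So it lies on $\Gamma'$ and is the point of entry.

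\subsection{Proof of (H4)}
If $x\in M'$ and $d(T^{-k}x,\cS)\ge\eta\Lambda^{-k}$ for all $k\ge1$, then the unstable manifold of $x$ extends for a distance at least $c\eta$ on both sides of $x$ \cite[Section 4.12]{CM}. By \eqref{eq:dist}, this applies with $\eta=c\theta^{2m}$. The clearance of a flight does not depend on its orientation, so by time reversal the stable manifold of $y$ satisfies the same bound. By \textbf{(H1)}, $d(x_0,y_0)\le C\theta^{4m}$. Since the cones are uniformly transverse, for large $m$ the two manifolds meet at an interior point $z$. Its orbit has no tangency. It makes the flights of $x$ in the past and those of $y$ in the future, while staying within $C\theta^{4m}$ of these orbits. For large $m$ it therefore has the required letters.

\subsection{Proof of (H5)}
By \cite[Lemmas 7.87 and 7.90]{CM} and the mixing of $\mu_0$, there is a rectangle with the following property. For any local unstable manifold $W^u$, any local stable manifold $W^s$, and all large $i$ and $j$, it is fully crossed by a smooth component of $T^iW^u$ and by a smooth component of $T^{-j}W^s$. (The same argument produces homoclinic points in \cite[Section 3]{CDLZ}.) We apply this to short pieces of the unstable manifold of $x$ and the stable manifold of $y$. The two components intersect at a point $T^iz$ whose orbit has no tangency, and $z$ satisfies \textbf{(H5)} with $n=i+j$.

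\end{document}
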